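\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gys}{\operatorname{gys}}
\newcommand{\Ann}{\operatorname{Ann}}

\title{Topological Schubert varieties of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every matroid has a Schubert variety in the category of topological spaces. It is a compact pseudomanifold with one cell for each flat. After all degrees are multiplied by a constant, its cohomology ring is the graded M\"obius algebra, its intersection cohomology is the combinatorial module of Braden, Huh, Matherne, Proudfoot and Wang, and its local intersection cohomology gives the Kazhdan--Lusztig polynomials. The constant must depend on the matroid: for projective geometries of large rank over $\F_p$, $p$ odd, it is divisible by $p$.
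\end{abstract}

\maketitle

\section{Introduction}

Swartz \cite{Sw} showed that the Folkman--Lawrence theorem \cite{FL} has a counterpart for matroids with no orientation: every geometric lattice is the intersection lattice of an arrangement of homotopy spheres of codimension one. He proposed to look next at even codimension, with complex hyperplane arrangements as the model. Anderson \cite{An} and Engstr\"om \cite{En} later gave explicit constructions, the latter in every codimension. These constructions control homotopy types but not local structure, so they do not reach the parts of complex geometry which rest on Poincar\'e duality.

Those parts have since become central to matroid theory. If $M$ is represented by a linear subspace of $\C^E$, then the closure of the subspace in $(\C\mathrm{P}^1)^E$ is the {\it Schubert variety} of $M$ \cite{AB}. It has one cell for each flat. Its cohomology ring is the graded M\"obius algebra, which led Huh and Wang \cite{HW} to the top-heavy theorem for representable matroids. Its local and global intersection cohomology give the Kazhdan--Lusztig polynomial \cite{EPW} and the $Z$-polynomial \cite{PXY}. For an arbitrary matroid, Braden, Huh, Matherne, Proudfoot and Wang \cite{BHMPW} built a module $\IH(M)$ which behaves like the intersection cohomology of a Schubert variety, although no space was available. Lee \cite{Le} has recently realized the graded M\"obius algebra as the tropical cohomology of a tropical variety.

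Our main theorem is that the missing space exists. For every matroid $M$ of rank $r$ there are an even integer $d$ and a compact pseudomanifold $Y \subseteq (S^d)^E$ of dimension $dr$ with one cell for each flat. With degrees multiplied by $d$, the integral cohomology ring of $Y$ is the graded M\"obius algebra, and the Goresky--MacPherson intersection cohomology of $Y$ is $\IH(M)$, with its module structure and its pairing. In particular, the coefficients of the Kazhdan--Lusztig polynomial of every matroid are local intersection Betti numbers of a singular point. In the classical case $d=2$. We prove that no single $d$ works for all matroids. The identification with $\IH(M)$ uses \cite{BHMPW}, and we do not obtain a new proof of the results of that paper.

The open cell of $Y$ cannot in general be a linear subspace of $(\R^d)^E$, since the V\'amos matroid violates Ingleton's inequality \cite{In}. We use instead a linear subspace which changes slowly with the sizes of the coordinates of a point, and which at each scale obeys only the rank conditions visible at that scale. This is in the spirit of Viro's patchworking \cite{Vi} and of Kapranov's degenerations of torus orbits in Grassmannians \cite{Ka}. A theorem of L\"uck and Oliver \cite{LO} removes the obstructions to joining the linear pieces.

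Section \ref{matroids} collects what we need about matroids and $\IH(M)$. In section \ref{schubert} we define Schubert spaces and compute their cohomology and intersection cohomology. The slowly changing subspaces are built in section \ref{families}, and the representation theorem is proved in section \ref{main}. The last section gives the lower bound on $d$.

Intersection cohomology has rational coefficients and middle perversity, and our reference for it is \cite{GM}. Two other facts from topology will be needed.

\begin{itemize}
\item A compact topological $m$-manifold, $m \ge 6$, whose interior is homeomorphic to $\R^m$ is a ball. Indeed, a collar \cite{Br2} shows that its boundary is a homotopy sphere, hence a sphere \cite{Ne}, and the Schoenflies theorem \cite{Br1} applies.
\item If $X^\circ$ is the complement of a closed subvariety of complex codimension greater than $n$ in a smooth complex variety $X$, then the pair $(X,X^\circ)$ is $n$-connected.
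\end{itemize}

\section{Matroids} \label{matroids}

Our terminology follows \cite{Ox}. Throughout, $M$ is a matroid with rank function $r$ on a set $E$ of $n$ elements, and $r=r(E)$. Loops do not affect the lattice of flats, so we assume that $M$ has none. A {\it minor} is a matroid $N=(M|A_1)/A_0$ with $A_0 \subseteq A_1 \subseteq E$. Minors may have loops, and those which come from different pairs $(A_0,A_1)$ are regarded as different. We write $S=A_1-A_0$ for the ground set of $N$ and $r_N$ for its rank function. If $z$ is indexed by $S$ and $T \subseteq S$, then $z_T$ is the restriction of $z$ to $T$.

For $p \in \R^S$ put $p(T)=\sum_{i \in T} p_i$. The {\it base polytope} $Q(N)$ is defined by $p(S)=r_N(S)$ and $p(T) \le r_N(T)$ for all $T$. When equality holds, $T$ is {\it tight} at $p$. The sets tight on a face are closed under union and intersection, and they determine the face. The atoms of the Boolean algebra which they generate are the {\it blocks} of the face. If $b$ is a block, then $p(b)$ is an integer which is constant on the face. The face on which $T$ is tight is $Q(N|T) \times Q(N/T)$.

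The {\it graded M\"obius algebra} $\B(M)$ is the free abelian group with a generator $y_F$ of degree $r(F)$ for each flat $F$. The product $y_Fy_G$ is $y_{F \vee G}$ if $r(F \vee G)=r(F)+r(G)$, and is zero otherwise. Let $\m$ be the ideal of elements of positive degree. The {\it Kazhdan--Lusztig polynomial} $P_M(t)$ of \cite{EPW} is $1$ if $r=0$ and has degree less than $r/2$ otherwise. The {\it $Z$-polynomial} \cite{PXY} is
$$Z_M(t)=\sum_F t^{r(F)} P_{M/F}(t).$$

\begin{thm} \cite[Theorems 1.6 and 1.9, and Section 6]{BHMPW} \label{bhmpw}
The graded $\B(M) \otimes \Q$-module $\IH(M)$ contains $\B(M) \otimes \Q$ and has the following properties.
\begin{enumerate}
\item[(a)] It has a nondegenerate symmetric form which pairs degree $j$ with degree $r-j$. This form satisfies $\langle y_Fa,b \rangle=\langle a,y_Fb \rangle$ and $\langle y_E,1 \rangle=1$.
\item[(b)] $\IH(M)/\Ann(y_F) \cong \IH(M/F)$ as graded modules over the ring $\B(M)/\Ann(y_F)=\B(M/F)$.
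\item[(c)] The Poincar\'e polynomials of $\IH(M)$ and $\IH(M)/\m \IH(M)$ are $Z_M(t)$ and $P_M(t)$.
\end{enumerate}
\end{thm}

Write $\I=\IH(M)$ and $\I_F=\I/\Ann(y_F)$, and give $\I_F$ the nondegenerate form $\langle y_Fa,b \rangle$. If $F \le G$, then $y_F$ divides $y_G$, so there is a surjection $\I_F \to \I_G$. The {\it socle} of $\I_F$ is the submodule killed by $\m$. It is the common kernel of the maps to the $\I_G$ with $G>F$, and it is the orthogonal complement of $\m\I_F$. So its dimension is $P_{M/F}(1)$. When $r>0$, the bound on the degree of $P_M$ says that
\begin{equation} \label{degrees}
(\m\I)^j=\I^j \ \mbox{ for } j \ge r/2, \qquad (\soc \I)^j=0 \ \mbox{ for } j \le r/2.
\end{equation}

\begin{lemma} \label{limit}
The natural map $\I/\soc \I \to \varprojlim_{F \ne \emptyset} \I_F$ is an isomorphism.
\end{lemma}

\begin{proof}
The map is injective, and its source has dimension $Z_M(1)-P_M(1)=\sum_{F \ne \emptyset} P_{M/F}(1)$. An element of the limit which vanishes at all $G>F$ has its $F$-component in $\soc \I_F$. Hence the dimension of the limit is at most the same sum.
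\end{proof}

\section{Schubert spaces} \label{schubert}

Let $d$ be a positive even integer and write $S^d=\R^d \cup \{\infty\}$. Given flats $F \le G$ and $z \in (S^d)^{G-F}$, the {\it zero set} of $z$ is $F \cup \{i:z_i=0\}$ and the {\it finite set} of $z$ is $F \cup \{i:z_i \ne \infty\}$.

\begin{defn} \label{def}
A {\bf $d$-Schubert space} for $M$ consists of a non-empty smooth submanifold $V(F,G)$ of $(\R^d-0)^{G-F}$ for each pair of flats $F \le G$, closed as a subset and invariant under positive scalars, whose closure $Y(F,G)$ in $(S^d)^{G-F}$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] The zero set and the finite set of every point of $Y(F,G)$ are flats.
\item[(b)] If the zero set or the finite set of $z \in (S^d)^{G-F}$ is a flat $H$, then $Y(F,G)$ and $Y(F,H) \times Y(H,G)$ coincide near $z$.
\item[(c)] $U(F,G)=Y(F,G) \cap (\R^d)^{G-F}$ is homeomorphic to $\R^{d(r(G)-r(F))}$. It has an orientation for which the projection to $(\R^d)^B$ has degree one for every basis $B$ of $(M|G)/F$.
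\end{enumerate}
\end{defn}

The projections in (c) are proper by (a). We also call $Y=Y(\emptyset,E)$ the Schubert space. Each $Y(F,G)$ contains the points $0=(0,\dots,0)$ and $\infty=(\infty,\dots,\infty)$. So (a) and (b) show that the points of $Y$ with finite set $F$ form the {\it cell}
$$C_F=U(\emptyset,F) \times \{\infty\},$$
and that the points with $z_F=0$ form the {\it slice}
$$Y_F=\{0\} \times Y(F,E).$$
The slice $Y_F$ is a Schubert space for $M/F$. It meets only the cells $C_G$ with $G \ge F$, and it meets $C_F$ in one point.

\begin{prop} \label{strata}
$Y$ is a compact oriented topological pseudomanifold of dimension $dr$, stratified by the cells $C_F$.
\end{prop}

\begin{proof}
The cell $C_E$ is dense. Let $R_F$ be the set of points of $Y(F,E)$ with no zero coordinate. In the coordinates $z_i/|z_i|^2$ it is a closed cone with vertex $\infty$. By (b), $Y$ coincides with $U(\emptyset,F) \times R_F$ near $C_F$. It remains to see that the link of the cone $R_F$ is stratified. Consider a point of $R_F$ with finite set $G>F$, and choose $j \in G-F$. Near this point the link is homeomorphic to the cross section $|z_j|=1$, which by (b) is locally the product of $R_G$ with a smooth hypersurface in $V(F,G)$. Descending induction on $F$ finishes the proof.
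\end{proof}

Let $F \le G$ and let $B$ be a basis of $(M|G)/F$. The zero locus of $z_B$ on $Y_F$ is $Y_G$. Pulling back the local orientation class of $(S^d)^B$ at $0$ gives a class $\tau_B \in H^{d|B|}(Y_F,Y_F-Y_G;\Z)$. In Borel--Moore homology,
\begin{equation} \label{cap}
\tau_B \cap [U(F,E)]=[U(G,E)].
\end{equation}
Indeed, the left side is an integer multiple of the right side. Capping with $\tau_{B'}$, where $B'$ is a basis of $M/G$, and using (c) for $B \cup B'$ and $B'$ shows that the integer is one.

\begin{prop} \label{ring}
$H^*(Y;\Z) \cong \B(M)$ as rings, with $y_F$ in degree $dr(F)$.
\end{prop}

\begin{proof}
All cells have even dimension. So $H^{dj}(Y;\Z)$ has a basis $\{y_F\}$ dual to the classes of the closed cells $\bar C_F$ with $r(F)=j$, and there is no other cohomology. Let $x_i$ be the pullback of the generator of $H^d(S^d)$ by $z_i$, and let $x_A=\prod_{i \in A}x_i$. If $|A|=r(F)$, then the value of $x_A$ on $\bar C_F$ is the degree of $z_A:\bar C_F \to (S^d)^A$. This is one if $A$ is a basis of $F$. Otherwise the map is not onto. For either some $i \in A$ lies outside $F$, and $z_i=\infty$, or some $i \in A$ is in the closure of $A-i$, and $z_{A-i}=0$ forces $z_i=0$. Hence $x_A=y_F$ when $A$ is a basis of $F$, and $x_A=0$ when $A$ is dependent. Since $x_i^2=0$, this is the multiplication of $\B(M)$.
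\end{proof}

Let $\IC$ be the intersection complex of $Y$, normalized to be the constant sheaf in degree zero on $C_E$. Near $C_G$, $G \ge F$, the pair $(Y,Y_F)$ is the product of the pair of manifolds $(U(\emptyset,G),U(F,G))$ with $R_G$. So $\IC$ restricts to the intersection complex of $Y_F$. Let $\iota$ be the inclusion of $Y_F$ and $B$ a basis of $F$. Multiplication by $\tau_B$ is a map $\iota^*\IC[-dr(F)] \to \iota^!\IC$. For any open set $O \supseteq Y_F$ we obtain restriction and Gysin maps
$$\res_F:\IH^j(O) \to \IH^j(Y_F), \qquad \gys_F:\IH^j(Y_F) \to \IH_c^{j+dr(F)}(O).$$
The image of $\gys_F\res_F a$ in $\IH(O)$ is $y_Fa$. Also, $\gys_F$ and $\res_F$ are adjoint for the intersection pairings. This is because a pairing of the intersection complex of $Y_F$ with itself into the shifted dualizing complex is determined by its restriction to the open cell, where the assertion is (\ref{cap}).

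The next proof adds one cell at a time and compares the result with an algebraic model, as in the computation of intersection cohomology from moment graphs \cite{BM}.

\begin{thm} \label{ih}
Let $Y$ be a $d$-Schubert space for $M$. There is an isomorphism of $\B(M)$-modules $\IH(Y) \cong \IH(M)$ which divides degrees by $d$ and preserves the pairings. The local intersection cohomology of $Y$ at any point of $C_F$ has Poincar\'e polynomial $P_{M/F}(t^d)$.
\end{thm}

\begin{proof}
We prove the following by descending induction on $F$.
\begin{enumerate}
\item[(i)] There is a $\B(M)$-linear isometry $\phi_F:\IH(Y_F) \to \I_F$, dividing degrees by $d$, which commutes with restriction to all $G>F$.
\item[(ii)] The local intersection cohomology of $Y_F$ at the point $Y_F \cap C_F$ has Poincar\'e polynomial $P_{M/F}(t^d)$, and $\IH(Y_F)$ maps onto it.
\end{enumerate}
The slice $Y_E$ is a point. The induction step at $F$ only involves flats above $F$, so we write it for $F=\emptyset$, with $r>0$. Put $Y^\times=Y-\{\infty\}$.

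Let $F \ne \emptyset$. Since $C_F$ is a Euclidean space, $H_c^*(C_F;\IC)$ is the stalk in (ii) shifted by $dr(F)$. It is therefore concentrated in degrees divisible by $d$. Filtering $Y^\times$ by open unions of cells, we see that the same is true of $\IH_c(Y^\times)$, and that
\begin{equation} \label{count}
\dim \IH(Y^\times)=\dim \IH_c(Y^\times)=\sum_{F \ne \emptyset} P_{M/F}(1).
\end{equation}
Let $O$ be an open union of cells in which $C_F$ is closed. Then $O$ contains $Y_F$. The composite
$$\IH(Y_F) \xrightarrow{\gys_F} \IH_c(O) \longrightarrow H_c^*(C_F;\IC)$$
is restriction to the stalk at $Y_F \cap C_F$, followed by multiplication by the generator of $H_c^{dr(F)}(C_F)$. By (ii) it is onto. Hence the images of the $\gys_F$, $F \ne \emptyset$, span $\IH_c(Y^\times)$. Dually, the restrictions embed $\IH(Y^\times)$ in $\varprojlim_{F \ne \emptyset} \IH(Y_F)$. By (i), Lemma \ref{limit} and (\ref{count}), they define a module isomorphism
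$$\alpha:\IH(Y^\times) \to \I/\soc \I.$$
In particular, each $\res_F$ is onto. The inverse transpose of $\alpha$ is an isomorphism
$$\beta:\IH_c(Y^\times) \to \m\I.$$
For $a,b \in \IH(Y^\times)$ we have
$$\langle \gys_F\res_F a,b \rangle=\langle \res_F a,\res_F b \rangle=\langle y_F\alpha(a),\alpha(b) \rangle,$$
so $\beta(\gys_F\res_F a)=y_F\alpha(a)$. The classes $\gys_F\res_F a$ span $\IH_c(Y^\times)$, and their images in $\IH(Y^\times)$ are the $y_Fa$. Therefore $\alpha$ and $\beta$ identify the natural map $\kappa:\IH_c(Y^\times) \to \IH(Y^\times)$ with the natural map $\m\I \to \I/\soc \I$.

Let $\Lambda$ be the link of $\infty$ in $Y$. There is an exact sequence
$$\IH_c^j(Y^\times) \xrightarrow{\kappa} \IH^j(Y^\times) \to \IH^j(\Lambda) \to \IH_c^{j+1}(Y^\times) \xrightarrow{\kappa} \IH^{j+1}(Y^\times).$$
The stalk of $\IC$ at $\infty$ is $\IH^j(\Lambda)$ in degrees $j<dr/2$ and is zero in the other degrees. By (\ref{degrees}), $\kappa$ is injective in degrees at most $dr/2$, and its cokernel is $\I/\m\I$, which lies in degrees less than $dr/2$. So the stalk is $\I/\m\I$, and $\IH(Y^\times)$ maps onto it.

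Finally, $\IH^j(Y)$ is $\IH^j(Y^\times)$ for $j<dr/2$, is $\IH^j_c(Y^\times)$ for $j>dr/2$, and is the image of $\kappa$ for $j=dr/2$. This proves (ii). By (\ref{degrees}), $\I$ is obtained in the same way from $\I/\soc \I$ and $\m\I$. Define $\phi_\emptyset$ by $\alpha$ in degrees $j \le dr/2$ and by $\beta$ in degrees $j \ge dr/2$. It identifies the two sequences
$$\IH_c(Y^\times) \to \IH(Y) \to \IH(Y^\times), \qquad \m\I \to \I \to \I/\soc \I.$$
It is an isometry and commutes with restrictions by the definitions of $\beta$ and $\alpha$. It is $\B(M)$-linear because $y_Fa$ is the image of $\gys_F\res_F a$ in $\IH(Y)$.
\end{proof}

\section{Families of subspaces} \label{families}

For a positive integer $c$ let $W_i=\C^c$, $i \in E$, and $W_T=\bigoplus_{i \in T}W_i$. A vector $w \in \R^S$ acts on $W_S$ by the operator $e^w$ which multiplies $W_i$ by $e^{w_i}$. We identify subspaces with their orthogonal projections in order to measure distances.

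The vector $w$ has a {\it $g$-gap} at a non-empty proper subset $T$ of $S$ if $w_j-w_i \ge g$ whenever $i \in T$ and $j \notin T$. A {\it $g$-system} consists of a continuous map $\sigma_N$ for each minor $N$, from $\R^S$ to the Grassmannian of complex subspaces of $W_S$ of dimension $cr_N(S)$. We require that $\sigma_N(w)$ be unchanged when the same constant is added to all coordinates of $w$, and that
\begin{equation} \label{product}
\sigma_N(w)=\sigma_{N|T}(w_T) \oplus \sigma_{N/T}(w_{S-T}) \quad \mbox{if $w$ has a $g$-gap at $T$.}
\end{equation}
The purpose of this section is to prove the following.

\begin{thm} \label{orbit}
There is an integer $c_0$ such that for every multiple $c$ of $c_0$ and every $\epsilon>0$ there is a smooth $g$-system $\sigma$, for some $g$, with these properties.
\begin{enumerate}
\item[(a)] For all $N$ and all $w^0$, the derivative of $w \mapsto e^{w-w^0}\sigma_N(w)$ at $w^0$ has norm at most $\epsilon$.
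\item[(b)] If $i$ is a loop of $N$, then $\sigma_N(w) \subseteq W_{S-i}$.
\end{enumerate}
\end{thm}

If (a) held with $\epsilon=0$, then $e^w\sigma_N(w)$ would be a constant subspace, which would be a linear representation of $cr_N$.

We begin with a family over the base polytope. A subspace $L$ of $W_S$ is {\it split} at $p \in Q(N)$ if, for every $T$ tight at $p$, we have $L=(L \cap W_T) \oplus (L \cap W_{S-T})$ and $\dim (L \cap W_T)=cr_N(T)$. Equivalently, $L$ is a direct sum of subspaces $L_b \subseteq W_b$ of dimension $cp(b)$, where $b$ runs over the blocks of the smallest face containing $p$.

\begin{lemma} \label{formal}
There is an integer $m$ such that, whenever $m$ divides $c$, there is a continuous family of subspaces $\Psi(p) \subseteq W_E$, $p \in Q(M)$, with $\Psi(p)$ split at $p$.
\end{lemma}

\begin{proof}
We use the following result \cite[Corollary 2.7]{LO}. Let a finite group $\Gamma$ act cellularly on a finite complex, and choose complex representations of the isotropy groups which are compatible under restriction and conjugation. Then for some $m$ there is a $\Gamma$-vector bundle whose fibers are the $m$-fold direct sums of the chosen representations.

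Let $\Gamma$ be the elementary abelian $2$-group with a basis element $\gamma_T$ for each $T \subseteq E$. Let $\gamma_T$ act on the $i$th coordinate of $\C^E$, and on $W_i$, by $-1$ if $i \in T$ and by $1$ otherwise. For a face $f$ of $Q(M)$ let $\Gamma_f$ be generated by the $\gamma_T$ with $T$ tight on $f$. Then $\Gamma_f \subseteq \Gamma_{f'}$ exactly when $f' \subseteq f$. Form a $\Gamma$-complex from $Q(M) \times \Gamma$ by identifying $(p,\gamma)$ with $(p,\gamma\gamma')$ for $p \in f$ and $\gamma' \in \Gamma_f$. To $\Gamma_f$ assign the representation $\C^B$, where the basis $B$ is any vertex of $f$. Different blocks $b$ of $f$ give different characters of $\Gamma_f$, and the character of $b$ occurs $|B \cap b|=p(b)$ times. So these representations do not depend on $B$ and are compatible. Restrict the resulting bundle to $Q(M) \times \{1\}$. By taking direct sums we may assume that $c=m \ge n$.

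It suffices to embed this bundle in $Q(M) \times W_E$ so that the embedding is $\Gamma_f$-equivariant over each face $f$. Over the face $p_i=1$, the $(-1)$-eigenbundle of $\gamma_{\{i\}}$ has rank $m$ and is trivial. Fix an isomorphism of it with $W_i$. Now extend over the faces $f$ in order of dimension, treating each block $b$ separately. If $p(b)=|b|$ on $f$, then $b$ is a singleton and the embedding has already been chosen. Otherwise we must extend a map from $\partial f$ to the space of linear injections $\C^{mp(b)} \to \C^{m|b|}$. This space is $2m$-connected, so the extension exists.
\end{proof}

Next we divide each element into small pieces. Choose distinct primes $k_i$, $i \in E$, so large that for every minor $N$ the following holds: faces of $Q(N)$ which all meet a set of diameter at most $\max_i 1/k_i$, in the supremum norm, have a common point. This is possible by compactness. Put
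$$k=\max_i k_i, \qquad c_0=m(n+1)\prod_i k_i,$$
and let $c$ be a multiple of $c_0$. A {\it slot} is a pair $(i,\ell)$ with $1 \le \ell \le k_i$. Decompose $W_i$ orthogonally into subspaces $W_{i\ell}$ of dimension $c/k_i$. For a set $I$ of slots let $W_I$ be the sum of the corresponding subspaces, and let $a(I)=\dim W_I/c$. We identify $T \subseteq S$ with the set of all slots of its elements. For a minor $N$ define
$$f_I(T)=r_N(T)+a(I-T), \qquad \rho(I)=\min_{T \subseteq S} f_I(T).$$
By \cite{Ed}, $\rho$ is the rank function of a polymatroid on the slots of $S$. Its base polytope $\tilde Q$ consists of the $x$ such that $0 \le x_{i\ell} \le 1/k_i$ and $p(x)=(\sum_\ell x_{i\ell})_{i \in S}$ lies in $Q(N)$.

Given $u \in \R^S$, the {\it height} of $(i,\ell)$ is $u_i+\ell$. A set $I$ is {\it initial} at $u$ if no slot in $I$ is higher than a slot outside $I$. Let $\tilde Q_u$ be the face of $\tilde Q$ on which $\sum (u_i+\ell)x_{i\ell}$ is least. Let $Q_u$ be the intersection of all faces of $Q(N)$ which meet $p(\tilde Q_u)$, and let $\T_u$ be the collection of sets tight on $Q_u$. The hyperplanes $u_i-u_j \in \Z$ triangulate $\R^S$ modulo constants. The face $Q_u$ only depends on the open simplex containing $u$, and $Q_{u'} \subseteq Q_u$ when $u'$ is in the closure of that simplex.

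\begin{lemma} \label{faces}
\begin{enumerate}
\item[(a)] $Q_u$ is not empty.
\item[(b)] If $I$ is initial at $u$, then every minimizer of $f_I$ belongs to $\T_u$.
\item[(c)] If $u$ has a $k$-gap at $T$, then $Q_u=Q_{u_T} \times Q_{u_{S-T}}$, where the factors are formed in $N|T$ and $N/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $\tilde Q_u$ the slots of each element are filled in order, so at most one of them is neither empty nor full. Applying this to the midpoint of $x,x' \in \tilde Q_u$ gives $|p(x)_i-p(x')_i| \le 1/k_i$. The choice of the $k_i$ now gives (a).

The greedy algorithm produces $x \in \tilde Q_u$ with $x(I)=\rho(I)$. For a minimizer $T$,
$$\rho(I)=x(I) \le p(x)(T)+a(I-T) \le f_I(T)=\rho(I).$$
So $T$ is tight at $p(x)$, which proves (b).

In (c), all slots of $T$ are strictly lower than all other slots. Hence $x(T)=\rho(T)=r_N(T)$ on $\tilde Q_u$, and $\tilde Q_u$ is the product of the corresponding faces for $N|T$ and $N/T$. Since the faces of a product are products of faces, (c) follows.
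\end{proof}

Let $G_u$ be the group of linear automorphisms of $W_S$ which preserve $W_{S-T}$ for all $T \in \T_u$. The subspaces which are split at the interior points of $Q_u$ lie in a single $G_u$-orbit $X_u$, since $G_u$ contains $GL(W_b)$ for each block $b$. If $L \in X_u$ and $T \in \T_u$, then the projection of $L$ to $W_T$ has dimension $cr_N(T)$. Let $X_u^\circ$ be the set of $L \in X_u$ whose projection to $W_I$ has dimension $c\rho(I)$ for every $I$ which is initial at $u$.

\begin{lemma} \label{generic}
$X_u-X_u^\circ$ is a closed subvariety of $X_u$ of complex codimension greater than $n$.
\end{lemma}

\begin{proof}
Fix an initial set $I$, write $f=f_I$, and let $A$ minimize $f$. Then $A \in \T_u$, so the projection of $L \in X_u$ to $W_I$ has dimension at most $c\rho(I)$. Let $L'$ be the projection of $L$ to $W_A$, and let $L''=L \cap W_{S-A}$. If the dimension is smaller than $c\rho(I)$, then either a non-zero $v \in L'$ vanishes on $I$, or a non-zero linear functional $\lambda$ on $W_{I-A}$ vanishes on $L''$. In the first case let $B$ be the largest member of $\T_u$ inside $A$ on which $v$ vanishes. In the second let $B$ be the smallest member of $\T_u$ which contains $A$ and all $i$ with $\lambda|_{W_i} \ne 0$.

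We claim that $f(B)>f(A)$. If not, then $a(I \cap (A \triangle B))$ is an integer. As the $k_i$ are distinct primes, each element of $A \triangle B$ has all or none of its slots in $I$. Let $J$ be the set of those which have all. In the first case $f(B \cup J) \le f(A)$, so $B \cup J$ is a minimizer and has the same rank as $A$. Then $L'$ projects injectively to $W_{B \cup J}$, where $v$ vanishes. In the second case $f(A \cup J) \le f(B)$, so $A \cup J$ is a minimizer of rank $r_N(A)+|J|$. Then $L''$ projects onto $W_J$, where $\lambda$ is supported. Both conclusions are absurd. Hence
$$c(f(B)-f(A)) \ge c/\textstyle\prod_i k_i>n.$$

Now fix $B$ and count dimensions. The Lie algebra of $G_u$ contains all maps $W_j \to W_i$ such that $j$ is in the smallest member of $\T_u$ containing $i$. By the choice of $B$, the orbit of $v$ in the quotient $W_A$ is open in $W_{A-B}$. The space $L' \cap W_{A-B}$ has dimension $c(r_N(A)-r_N(B))$. So for a fixed $v$ the condition $v \in L'$ has codimension $c|A-B|-c(r_N(A)-r_N(B))$ in $X_u$. The vector $v$ varies in a space of dimension $c|A-B|-c\,a(I \cap (A-B))$. The difference of these numbers is $c(f(B)-f(A))$.

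Similarly, the orbit of $\lambda$ is open in the dual of $W_{B-A}$, and the projection of $L''$ to $W_{B-A}$ has dimension $c(r_N(B)-r_N(A))$. This is the codimension of the condition $\lambda|_{L''}=0$. The functional $\lambda$ varies in a space of dimension $c\,a(I \cap (B-A))$. The difference is again $c(f(B)-f(A))$.
\end{proof}

\begin{prop} \label{continuous}
There is a $2k$-system $L$ with $L_N(u) \in X_u^\circ$ for all $N$ and $u$.
\end{prop}

\begin{proof}
We first find a $2k$-system $\Phi$ with $\Phi_N(u) \in X_u$. For each minor choose a point of $Q_u$ at each vertex $u$ of the triangulation and extend linearly. This gives continuous maps $p_N$ with $p_N(u) \in Q_u$.

Fix $N$ and $u$. For $g \in [k,2k]$, cut $S$ at all the $g$-gaps of $u$. Each piece is the ground set of the minor $N'=(M|A_1')/A_0'$ obtained from $N$ by contracting the lower pieces and deleting the higher ones. For $i$ in this piece let
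$$q_i^g(u) \in Q(M|A_0') \times Q(N') \times Q(M/A_1') \subseteq Q(M)$$
have middle component $p_{N'}(u_{A_1'-A_0'})$, and let its other components be the barycenters. Put
$$q_i(u)=\frac{1}{k}\int_k^{2k} q_i^g(u)\,dg.$$
This is continuous in $u$, because $q_i^g$ is continuous at $u$ for all but finitely many $g$.

Let $D=A_1'-A_0'$ be one of the pieces for $g=k$. The point $q_i(u)$ is the same for all $i \in D$, and we call it $q_D$. By Lemma \ref{faces}(c), $A_0'$ and $A_1'$ are tight at $q_D$, and the $D$-component of $q_D$ lies in $Q_{u_D}$. Define
$$\Phi_N(u)=\bigoplus_D \big(\Psi(q_D) \cap W_D\big).$$
This subspace is split at a point of $\prod_D Q_{u_D}=Q_u$, so it belongs to $X_u$. Its orthogonal projection agrees on $W_i$ with the orthogonal projection to $\Psi(q_i(u))$, so it is continuous in $u$. It satisfies (\ref{product}) at every $2k$-gap.

By induction on $|S|$ we now construct a homotopy of $2k$-systems $L^s$, with $L_N^s(u) \in X_u$, $L^0=\Phi$ and $L_N^1(u) \in X_u^\circ$. The points with a $2k$-gap form a subcomplex of the triangulation. There $L_N^s$ is prescribed by (\ref{product}), and by induction the prescriptions for different gaps agree. The direct sum lies in $X_u$ by Lemma \ref{faces}(c). For $s=1$ it lies in $X_u^\circ$. Indeed, if the gap is at $T$, then every initial set $I$ satisfies $I \subseteq T$ or $I \supseteq T$, and in these two cases $\rho(I)$ is $\rho_{N|T}(I)$ or $r_N(T)+\rho_{N/T}(I-T)$.

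Finitely many simplices remain, all of dimension less than $n$. If $u'$ is in the boundary of the simplex of $u$, then $X_{u'} \subseteq X_u$ and $X_{u'}^\circ \subseteq X_u^\circ$. By Lemma \ref{generic} the pair $(X_u,X_u^\circ)$ is $n$-connected. So the homotopy extends over one simplex at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}]
Let $K$ be large, and let $D(w)$ multiply $W_{i\ell}$ by $e^{-w_i-K\ell}$. Put
$$\sigma^0_N(w)=D(w)L_N(w/K).$$
This is a $2kK$-system. It satisfies (b), since a loop belongs to every $\T_u$. We claim that
\begin{equation} \label{pseudo}
\eta(K)=\sup_{w,\ |v| \le 1} \operatorname{dist}\big(\sigma^0_N(w+v),\,e^{-v}\sigma^0_N(w)\big) \longrightarrow 0 \quad \mbox{as } K \to \infty.
\end{equation}

Each linear order of the slots determines a closed convex {\it chamber}, namely the set of $u$ for which the heights weakly increase in this order. There are finitely many chambers, and the operators $e^{-v}$ are uniformly Lipschitz on the Grassmannian. After subdividing the segment from $w$ to $w+v$, we may therefore assume that $u=w/K$ and $u'=(w+v)/K$ are in the same chamber. The subspaces to be compared are then $DL_N(u')$ and $DL_N(u)$, where $D=D(w+v)$.

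On this chamber the projections of $L_N$ to the initial segments of the order have constant dimensions. So $L_N$ takes its values in a single orbit of the group of block lower triangular matrices. Shrinking all gaps longer than $2k$ to length $2k$ preserves the chamber and does not change $L_N$. Hence $L_N$ is uniformly continuous, and its values on the chamber form a compact subset of the orbit. It follows that $L_N(u')=hL_N(u)$ for a block lower triangular $h$ which tends to the identity, uniformly, as $K \to \infty$. Now
$$DL_N(u')=(DhD^{-1})\,DL_N(u).$$
The diagonal entries of $D$ weakly decrease along the order. So conjugation by $D$ multiplies each entry of $h-1$ by a number between $0$ and $1$. This proves (\ref{pseudo}).

It remains to smooth $\sigma^0$. Convolve the orthogonal projection to $\sigma_N^0(w)$ with a smooth probability density of width $\theta$ in each variable $w_i$, using the same density for all variables and all minors. By (\ref{pseudo}), the result is within $O(\theta+\eta)$ of the projection to $\sigma^0_N(w)$, and its derivative at $w$ is within $O(\theta+\eta/\theta)$ of the derivative at $v=0$ of the projection to $e^{-v}\sigma^0_N(w)$. The constants only depend on $c$ and $n$. Let $\sigma_N(w)$ be spanned by the eigenvectors of the convolution whose eigenvalues exceed $1/2$. Then (b) still holds, and so does (\ref{product}) with $g=2kK+1$. Choosing first $\theta$ small and then $K$ large gives (a).
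\end{proof}

\section{The representation theorem} \label{main}

\begin{thm} \label{rep}
For every matroid $M$ without loops there is an even integer $d_0$ such that $M$ has a $d$-Schubert space whenever $d$ is a positive multiple of $d_0$.
\end{thm}

\begin{proof}
Let $d_0=2c_0$ and $d=2c$, and identify $W_i$ with $\R^d$. We may assume that $c \ge 3$. Take $\sigma$ from Theorem \ref{orbit} with $\epsilon$ small compared to $1/\sqrt{n}$. For $t \in \R_{>0}^S$ write $z/t=(z_i/t_i)$, and for $z \in W_S$ write $|z|=(|z_i|)$. For each minor define
$$V(N)=\{z \in \textstyle\prod_{i \in S}(W_i-0) \ : \ z/|z| \in \sigma_N(\log |z|)\}.$$
It is a point if $S$ is empty, and it is empty if $N$ has a loop. It is closed in $\prod (W_i-0)$ and invariant under scalars. Where $\log|z|$ has a $g$-gap at $T$, it coincides with $V(N|T) \times V(N/T)$. We will show that the sets $V(F,G)=V((M|G)/F)$ form a Schubert space.

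We begin with a smooth approximation. Fix a smooth function $\chi$ on $[0,\infty)$ such that $\chi=1$ near $0$, $\chi(s)=s$ for $s \ge 2$, $\chi(s) \ge \max(1,s)$ and $0 \le \chi' \le 1$. For $\delta \in \R_{>0}^S$ put $t_i(z)=\delta_i\chi(|z_i|/\delta_i)$ and
$$Z_\delta(N)=\{z \in W_S \ : \ z/t(z) \in \sigma_N(\log t(z))\}.$$
We claim that $Z_\delta(N)$ is a smooth manifold diffeomorphic to $\R^{dr_N(S)}$.

Let $z^0 \in Z_\delta(N)$, $t^0=t(z^0)$ and $w^0=\log t^0$. In the coordinates $\zeta=z/t^0$ the defining condition is $\zeta \in e^{w-w^0}\sigma_N(w)$, where $w=\log t(z)$. At $z^0$ we have $\|dw\| \le \|d\zeta\|$ and $\|\zeta^0\| \le \sqrt{n}$, in the Euclidean norm. By Theorem \ref{orbit}(a), the equations of $Z_\delta(N)$ are transverse, and the tangent space is the graph of a real linear map $\sigma_N(w^0) \to \sigma_N(w^0)^\perp$ of norm less than $1/4$. We orient $Z_\delta(N)$ by projecting its tangent space to the complex space $\sigma_N(w^0)$.

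Since $\zeta^0 \in \sigma_N(w^0)$, there is a tangent vector $\zeta^0+\xi$ with $\|\xi\| \le \|\zeta^0\|/4$, strictly if $z^0 \ne 0$. The derivative of the proper function $\psi=\sum \log(\delta_i^2+|z_i|^2)$ along this vector is
$$2\sum_i \omega_i \operatorname{Re}\langle \zeta^0_i,\zeta^0_i+\xi_i \rangle, \qquad \omega_i=\frac{(t^0_i)^2}{\delta_i^2+|z^0_i|^2} \in [1/2,2].$$
This is positive when $z^0 \ne 0$. Near the origin $Z_\delta(N)$ is a linear subspace, on which $\psi$ has a nondegenerate minimum. The claim follows. Near any of its points, $V(N)$ coincides with $Z_\delta(N)$ for small $\delta$. So $V(N)$ is also an oriented smooth manifold of dimension $dr_N(S)$, if it is not empty.

Next we let the approximation degenerate. Fix $\delta$ and put
$$Z(N)=\bigcup_{T \subseteq S} \{0_T\} \times V(N/T), \qquad \hat Z(N)=(Z(N) \times \{0\}) \cup \bigcup_{\lambda>0} \lambda Z_\delta(N) \times \{\lambda\}.$$
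Note that $\lambda Z_\delta=Z_{\lambda\delta}$. Let $z \in W_S$ be non-zero, and let $T=\{i:z_i=0\}$. Near $(z,0)$ the numbers $t_i$ for $Z_{\lambda\delta}$ are small when $i \in T$ and equal $|z_i|$ when $i \notin T$. By (\ref{product}),
\begin{equation} \label{local}
\hat Z(N) \ \mbox{ coincides with } \ \hat Z(N|T) \times V(N/T) \ \mbox{ near } (z,0).
\end{equation}
By induction on $|S|$, $\hat Z(N)$ is a closed cone in $W_S \times [0,\infty)$.

Suppose that $N$ has no loops. We show, again by induction, that $\hat Z(N)$ is homeomorphic to a closed half-space with boundary $Z(N) \times \{0\}$. This is clear if $S$ is empty. Otherwise let $\Lambda$ be the link of the cone. The part of $\Lambda$ where $\lambda>0$ is homeomorphic to $Z_\delta(N)$. Near a point where $\lambda=0$, use (\ref{local}) and the cross section $|z_j|=1$ for some $j \notin T$. This shows that $\Lambda$ is locally the product of the half-space $\hat Z(N|T)$ with a smooth hypersurface in $V(N/T)$. Thus $\Lambda$ is a compact topological manifold whose boundary is the link of $Z(N)$ and whose interior is $\R^{dr_N(S)}$. So $\Lambda$ is a ball, which completes the induction.

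In particular $Z(N)$ is homeomorphic to $\R^{dr_N(S)}$. The complement of $V(N)$ in $Z(N)$ is a finite union of manifolds of smaller dimension. Hence $V(N)$ is non-empty and dense in $Z(N)$. Near $V(N) \times \{0\}$ the half-space is $V(N) \times [0,\infty)$. So the orientation of $Z_\delta(N)$ induces an orientation of $Z(N)$ which agrees with that of $V(N)$ and does not depend on $\delta$.

Now let $B$ be a basis of $N$. The set of vanishing coordinates of a point of $Z(N)$ is a flat, because $V(N/T)$ is empty for other $T$. So the homogeneous map $(z_B,\lambda):\hat Z(N) \to W_B \times [0,\infty)$ only vanishes at the origin, and it is proper. It follows that $z_B$ has the same degree on $Z(N)$ as on $Z_\delta(N)$. Choose $\delta_i=1$ for $i \in B$ and $\delta_j=e^g$ for $j \notin B$. Wherever $z_B$ is small, (\ref{product}) gives $\sigma_N(\log t(z))=W_B \oplus 0$. Hence there $Z_\delta(N)$ coincides with $W_B$, with its complex orientation, and the degree is one. This proves condition (c) of Definition \ref{def}.

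Finally, let $z \in (S^d)^S$, and let $T$ be either $\{i:z_i=0\}$ or $\{i:z_i \ne \infty\}$. If $T$ is non-empty and proper, then the points of $\prod (W_i-0)$ near $z$ have a $g$-gap at $T$. So near $z$ the closure of $V(N)$ is the product of the closures of $V(N|T)$ and $V(N/T)$. The second factor is empty unless $T$ is a flat. This proves (a) and (b).
\end{proof}

Combining this with Propositions \ref{strata} and \ref{ring} and Theorem \ref{ih} gives the result stated in the introduction.

\begin{cor}
For every matroid $M$ there are an even integer $d$ and a compact oriented pseudomanifold $Y$ of dimension $dr$, with one cell for each flat, such that
$$H^*(Y;\Z) \cong \B(M) \quad \mbox{and} \quad \IH(Y) \cong \IH(M),$$
with degrees multiplied by $d$. The intersection Poincar\'e polynomial of $Y$ is $Z_M(t^d)$. The local intersection Poincar\'e polynomial at the zero-dimensional cell is $P_M(t^d)$.
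\end{cor}

The links of the cones $U(F,E)$ form an arrangement of spheres of codimension $d$ whose intersection lattice is the lattice of flats. Thus the open cell of $Y$ is the cone on an arrangement of the kind proposed in \cite{Sw}, and $Y$ is a compactification of that cone.

\section{Projective geometries} \label{bound}

We have made no attempt to find the smallest $d_0$. The following shows that it cannot be chosen independently of $M$. In particular, the classical value $d=2$ is not always possible.

\begin{thm}
Let $p$ be an odd prime and let $M$ be the projective geometry of rank $2p^2+1$ over $\F_p$. If $M$ has a $d$-Schubert space, then $p$ divides $d$.
\end{thm}

\begin{proof}
Cohomology has coefficients in $\F_p$, and $\mathcal{P}^1$ is the first Steenrod power \cite{SE}. Flats are subspaces of $\F_p^{2p^2+1}$. Write $Z_F=\{0\} \times U(F,E)$ and $Z=Z_0$. Then $Z_F \cap Z_G=Z_{F+G}$. For $F \le G$ the cohomology of $(Z_F,Z_F-Z_G)$ is one-dimensional, and by (\ref{cap}) it is generated by $\tau_B$ for any basis $B$ of $G/F$. Consequently, if $F \le F'$ and $F' \cap G=F$, then the inclusion
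\begin{equation} \label{persp}
(Z_{F'},Z_{F'}-Z_{F'+G}) \hookrightarrow (Z_F,Z_F-Z_G)
\end{equation}
is an isomorphism in cohomology.

Let $C$ be cyclic of order $p$ and let $R=\F_p[C]$. Write $\F_p^{2p^2+1}=R^{2p} \oplus \F_p e$. Let $\Delta$ be the join of $2p$ copies of $C$. It is a $(2p-2)$-connected free $C$-complex, so $H^{2p-2}(\Delta/C)$ is generated by $x^{p-1}$, where $x$ generates $H^2(BC)$. A simplex $s=(h_j)_{j \in J}$ of $\Delta$ determines a surjection
$$\pi_s:R^J \to R, \qquad (v_j) \mapsto \sum h_jv_j.$$
For a subspace $A$ of $R$ put
$$\ZZ(A)=\bigcup_s \bar s \times Z_{\pi_s^{-1}A} \subseteq \Delta \times Z.$$
This is a closed neighborhood retract. The group $C$ acts through $\Delta$, and $h\ZZ(A)=\ZZ(hA)$. For $A \subseteq A'$ write $[A,A']$ for the pair $(\ZZ(A),\ZZ(A)-\ZZ(A'))$. Filter it by the skeleta of $\Delta$. By (\ref{persp}) its cohomology is free over $H^*(\Delta)$ on a Thom class, that is, a class which restricts to a generator on each fiber. If $A$ and $A'$ are invariant, then the same holds for the quotient by $C$ over $H^*(\Delta/C)$, since $C$ acts trivially on a one-dimensional vector space over $\F_p$. We compute $\mathcal{P}^1$ on a Thom class $u$ of $[0,R]/C$ in two ways.

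Suppose first that $A'=A \oplus \F_pb$. Extend each $\pi_s$ by $e \mapsto b$, and use the extended maps to define a pair $[A,A']^+$. There are maps
\begin{equation} \label{zigzag}
[A,A'] \hookleftarrow [A,A']^+ \xrightarrow{\ z_e\ } (\R^d,\R^d-0).
\end{equation}
The first is an isomorphism in cohomology by (\ref{persp}), and the second pulls the generator back to a Thom class. If $A$ and $A'$ are invariant, then $C$ fixes $b$ modulo $A$, and (\ref{zigzag}) is equivariant for the trivial action on $\R^d$. Hence $\mathcal{P}^1$ kills the Thom class of $[A,A']/C$.

Next suppose that $A \subseteq A' \subseteq A''$ are invariant. Pull back a Thom class of $[A',A'']/C$ by a retraction of a neighborhood of $\ZZ(A')/C$ in $\ZZ(A)/C$, and multiply it by a Thom class of $[A,A']/C$. By excision the product is a class on $[A,A'']/C$. On the fiber over a vertex it is the product of the Thom classes of two nested submanifolds, so it is a Thom class. The powers of the augmentation ideal form a complete invariant flag in $R$. The Cartan formula now gives $\mathcal{P}^1u=0$.

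On the other hand, let $A_1$ be the line spanned by $1 \in R$, and let $u_1$ be a Thom class of $[0,A_1]$. The translates of $A_1$ form a direct sum decomposition of $R$. So the projection to $\Delta$, together with $\zeta \mapsto (h^{-1}\zeta)_{h \in C}$, defines a map of pairs
$$[0,R]/C \longrightarrow \Delta \times_C [0,A_1]^C,$$
where $C$ permutes the factors of the power. The external power of $u_1$ \cite{SE} pulls back to a class whose restriction to a fiber is a product of classes $\tau_{\{i\}}$, with $i$ running over a basis of $R^J/\ker \pi_s$. This is a Thom class. Apply the functor $\Delta \times_C (\ \cdot\ )^C$, which preserves isomorphisms in cohomology, to (\ref{zigzag}) for the pair $[0,A_1]$. We see that $\mathcal{P}^1$ acts on the external power of $u_1$ as it does on the Thom class of the vector bundle $\Delta \times_C (\R^d)^C$. That bundle is a sum of complex line bundles, with $d/2$ of them having first Chern class $ax$ for each $a \in \F_p$. Therefore
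$$\mathcal{P}^1u=\frac{d}{2}\sum_{a \in \F_p}(ax)^{p-1}u=-\frac{d}{2}\,x^{p-1}u.$$
Since $x^{p-1}u \ne 0$, the prime $p$ divides $d$.
\end{proof}

\end{document}
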